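\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

\begin{document}
\title{Cube-Root Acceleration for Regularized Convex Problems\\ on the Simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}
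\maketitle

\begin{abstract}
We determine how far acceleration can go when a smooth convex function plus a known regularizer is minimized over the simplex or an $\ell_1$ ball, with smoothness measured in the $\ell_1$ norm. The accelerated rate $N^{-2}$ is optimal if the Hessian is only bounded. We prove that any H\"older continuity of the Hessian allows a faster global rate, using only values and gradients and with polylogarithmic dependence on the dimension. For a Lipschitz Hessian the error after $N$ gradients is $\widetilde O(N^{-3})$, which is optimal up to logarithms even among randomized methods. For H\"older exponent $\nu$ the optimal deterministic rate is $N^{-\min\{3,\,2+3\nu/2\}+o(1)}$, and we find its dependence on all constants. In particular, gradients are as informative as Hessians when $\nu\le2/3$. With a strongly convex regularizer, the cost per digit falls from the square root of the condition number to its cube root. The result applies to entropic Jordan--Kinderlehrer--Otto steps with nonlocal, nonquadratic interaction energies.
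\end{abstract}

\section{Introduction}
Consider the composite problem
\begin{equation}\label{eq:problem}
\min_{x\in\R^m}P(x),\qquad P(x):=F(x)+T(x).
\end{equation}
The smooth convex function $F$ is accessed through values and gradients. The convex regularizer $T$ is known, and its domain lies in the probability simplex or, more generally, in an $\ell_1$ ball of radius $R$. Entropic Jordan--Kinderlehrer--Otto (JKO) steps \cite{JKO,Peyre}, mean-field models, and sparse regression have this form. We measure smoothness by the largest entry $L$ of $|\nabla^2F|$. For a bounded interaction kernel, this constant does not grow when the grid is refined.

The generalized conditional gradient method \cite{BLM} solves \eqref{eq:problem} by alternating $\nabla F$ and $\nabla T^*$. Chen and Xu \cite{CX} equip it with momentum and a computable certificate. In terms of a relative curvature, they prove a global linear rate and a square-root rate near a nondegenerate minimizer. In terms of norms, square-root rates hold globally. Accuracy $\eps$ takes $O(\sqrt{LR^2\log m/\eps})$ gradients, or $O(\sqrt{L/\sigma}\log(1/\eps))$ gradients if $T$ is $\sigma$-strongly convex in $\ell_1$ \cite{Nesterov,DG}.

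There are good reasons to expect nothing better. The square root is optimal on the $\ell_1$ ball for functions with Lipschitz gradient \cite{GN}. In Euclidean space it is already optimal for quadratics \cite{NY}, so further smoothness does not help a gradient method there. Relative smoothness alone permits no acceleration \cite{DTdB,AO}.

We show that further smoothness does help on the simplex. Let the entries of $\nabla^2F$ be $\nu$-H\"older in $\ell_1$ with constant $M$, and put
\begin{equation}\label{eq:kappa}
\kappa_L:=\frac{LR^2}{\eps},\qquad \kappa_M:=\frac{MR^{2+\nu}}{\eps}.
\end{equation}
In high dimension, the optimal number of gradient evaluations for a deterministic method is
\begin{equation}\label{eq:formula}
\mathcal N:=\min\Bigl\{\kappa_L^{1/2},\ \kappa_L^{1/3}+\kappa_M^{2/(4+3\nu)}\Bigr\},
\end{equation}
up to a factor $\kappa_L^{o(1)}$ and a power of $\log m$ (Corollary~\ref{cor:minimax}). Three consequences follow.
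\begin{enumerate}
\item With a Lipschitz Hessian, $N$ gradients give error $\widetilde O((LR^2+MR^3)/N^3)$. Only logarithms are lost here, and no randomized method improves the exponent.
\item For $\nu\le2/3$ and fixed $L,M,R$, gradients alone attain the exponent $2/(4+3\nu)$. An oracle returning all derivatives cannot improve it.
\item For every $\nu>0$ and every $\sigma$-strongly convex regularizer, the cost per digit is $\widetilde O((L/\sigma)^{1/3})$ gradients, after an explicit additive term. The bound is global and needs no nondegeneracy.
\end{enumerate}
These are information bounds for the oracle of $F$. They do not bound the number of calls to $\nabla T^*$.

The method keeps a shrinking set of level cuts and searches toward its center. A step that fails to decrease the objective produces a gradient difference, which we call a \emph{witness}. The center is a Gaussian average of entropic projections, with a covariance learned from the witnesses. Many failures force the matrix of witnesses to have a large weighted nuclear norm. Convexity and continuity of the Hessian rule this out, once the objective has been averaged along rays.

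The closest results give the rate $N^{-3}$ on the $\ell_1$ ball in other classes. Ouyang \cite{Ouyang} obtained it for quadratics, and we claim no priority for that case. Loginov et al.\ \cite{Loginov} and Mart\'inez-Rubio et al.\ \cite{MG,MBGM} obtained it for functions that are smooth in the \emph{Euclidean} norm. Their constant can be as large as $mL$, and by \cite{GN} it cannot be replaced by $L$ in their class. Karmarkar, O'Carroll, and Sidford \cite{KOS} improved on first-order rates for bilinear matrix games. We share their observation that a matrix with bounded entries has small Frobenius norm in the local metric of the entropy. The exponent $2/(4+3\nu)$ is known for methods that evaluate Hessians \cite{ASS,CGM}. Our contribution is the gradient-only upper bound for nonquadratic functions with $\ell_1$ constants, and the resulting formula \eqref{eq:formula}.

Several tools are borrowed. Level methods go back to the work surveyed in \cite{Lan}, and our line search is that of $\eps$-subgradient methods \cite{HL}. Gaussian centers of nested sets are used in \cite{BKLLS,Loginov,MG}. The covariance update combines full-matrix AdaGrad \cite{DHS} with exponential weights. It is a form of online matrix factorization, for which polylogarithmic guarantees appear in \cite{NTU}.

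Section~\ref{sec:centers} constructs the centers, and Section~\ref{sec:method} states the method. Sections~\ref{sec:analysis} and~\ref{sec:lower} contain the upper and lower bounds. Section~\ref{sec:jko} treats JKO steps, and Section~\ref{sec:conclusion} lists open questions.

\section{Entropic centers of nested convex sets}\label{sec:centers}

\subsection{Setting and normalization}
Write $B(x,R)$ for a closed $\ell_1$ ball and $\|A\|_{\max}=\max_{i,j}|A_{ij}|$. This is the norm of $A$ from $\ell_1$ to $\ell_\infty$. For $C\succeq0$, write $\|s\|_C^2=s^\top Cs$.

\medskip\noindent
\emph{Assumption {\rm(A)}.} The function $T$ is proper, closed, and convex, with $\dom T\subseteq B(x_c,R)$. The function $F$ is convex and $C^2$ on a neighborhood of $B(x_c,2R)$. For some $0<\nu\le1$ and all $x,x'\in B(x_c,2R)$,
\begin{equation}\label{eq:smooth}
\|\nabla^2F(x)\|_{\max}\le L,\qquad
\|\nabla^2F(x)-\nabla^2F(x')\|_{\max}\le M\|x-x'\|_1^\nu .
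\end{equation}

An \emph{evaluation} returns $F(x)$ and $\nabla F(x)$. The constants are known, and computation with $T$ and stored data is not counted. An \emph{$\eps$-solution} satisfies $P(x)-\min P\le\eps$. We assume $\kappa_L\ge1$ and set
$$
n:=2m,\qquad D:=1+\log n,\qquad \Lambda:=\log(3+\kappa_L+\kappa_M).
$$
The letter $c$ denotes positive absolute constants that may change from line to line.

Let $\Delta\subset\R^n$ be the simplex and $\B=\{x\in\R^n:\|x\|_1\le2\}$. The map $(p^+,p^-)\mapsto x_c+R(p^+-p^-)$ sends $\Delta$ onto $B(x_c,R)$ and $\B$ onto $B(x_c,2R)$. After this substitution we may assume that $\dom T\subseteq\Delta$ and that \eqref{eq:smooth} holds on $\B$ with $L=\eps\kappa_L$ and $M=\eps\kappa_M$. We use this normalization through Section~\ref{sec:global}. Let $\mathcal C$ be the class of convex $C^2$ functions on $\B$ that satisfy these two bounds.

\subsection{A Gaussian average of entropic projections}
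Let $\Ent(x)=\sum_jx_j\log(nx_j)$, which takes values in $[0,\log n]$ on $\Delta$. For a nonempty compact convex set $K\subseteq\Delta$ and a matrix $C\succeq0$, define
$$
\varphi_{K,C}(g):=\min_{x\in K}\bigl\{\Ent(x)+\ip{\diag C-g}{x}\bigr\}.
$$
The minimizer $x_{K,C}(g)$ is unique and equals $-\nabla\varphi_{K,C}(g)$. With $g\sim N(0,C)$, the \emph{center} and the \emph{potential} are
$$
z(K,C):=\E\,x_{K,C}(g)\in K,\qquad \Phi(K,C):=\E\,\varphi_{K,C}(g).
$$
The term $\diag C$ makes the potential increase when $C$ increases. It resembles the second-order correction in multiplicative weights \cite{HK}. Csisz\'ar's inequality for entropic projections \cite{Csiszar} states that
\begin{equation}\label{eq:pyth}
\Ent(x)+\ip{\diag C-g}{x}\ge\varphi_{K,C}(g)+\KL\bigl(x\,\|\,x_{K,C}(g)\bigr),\qquad x\in K.
\end{equation}

The next lemma bounds each move of the center in a norm that may be chosen after the move.

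\begin{lemma}[Movement of the center]\label{lem:move}
Let $N\ge3$, and let $\Delta\supseteq K_1\supseteq K_1'\supseteq\dots\supseteq K_N\supseteq K_N'$ be nonempty compact convex sets. Let $0=C_0\preceq C_1\preceq\dots\preceq C_N$ have diagonal entries at most one. Put $s_k=z(K_k',C_{k-1})-z(K_k,C_{k-1})$. Then
$$
\sum_{k=1}^N\|s_k\|_{C_k}\le cD\sqrt{\log N}.
$$
\end{lemma}
\begin{proof}
Fix $k$ and abbreviate $K=K_k$, $K'=K_k'$, $C=C_{k-1}$, and $E=C_k-C_{k-1}$. Put $z=z(K,C)$, $z'=z(K',C)$, $s=z'-z$, and
$$
\alpha:=\Phi(K',C)-\Phi(K,C),\qquad \alpha':=\Phi(K',C+E)-\Phi(K',C).
$$

\emph{Shrinking the set.} Write $g=C^{1/2}\xi$ with $\xi$ standard Gaussian, and let $d(\xi)=\varphi_{K',C}(g)-\varphi_{K,C}(g)$. By \eqref{eq:pyth}, $d\ge\KL(x_{K',C}(g)\|x_{K,C}(g))\ge0$. Joint convexity of $\KL$ and the Hellinger bound give
\begin{equation}\label{eq:hell}
\sum_j\Bigl(\sqrt{z_j'}-\sqrt{z_j}\Bigr)^2\le\KL(z'\|z)\le\E d=\alpha .
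\end{equation}
We have $\nabla d=-C^{1/2}(x_{K',C}(g)-x_{K,C}(g))$. Since $\|x\|_C\le1$ on $\Delta$, this gradient has Euclidean norm at most $2$. The Gaussian Poincar\'e inequality therefore gives $(\E d^2)^{1/2}\le\alpha+2$. Integration by parts gives $C^{1/2}s=-\E[\xi d]$. For a unit vector $u$, $\zeta=\ip u\xi$, and $t\ge0$, we have $\E(\zeta-t)_+^2\le e^{-t^2/2}$, so
$$
\E[\zeta d]\le t\alpha+\E[(\zeta-t)_+d]\le t\alpha+e^{-t^2/4}(\alpha+2).
$$
Taking $t=2\sqrt{\log N}$ yields
\begin{equation}\label{eq:old}
\|s\|_C\le(2\sqrt{\log N}+1)\alpha+2/N .
\end{equation}

\emph{Enlarging the covariance.} Let $\tilde g\sim N(0,E)$ be independent of $g$, and let $x'=x_{K',C}(g)$. By \eqref{eq:pyth} and the Gibbs variational formula,
$$
\varphi_{K',C+E}(g+\tilde g)-\varphi_{K',C}(g)
\ge-\log\sum_jx_j'e^{\tilde g_j-E_{jj}}
\ge1-\sum_jx_j'e^{\tilde g_j-E_{jj}} .
$$
Take expectations and use $1-e^{-t/2}\ge t/3$ on $[0,1]$. This gives $\alpha'\ge\frac13\sum_jz_j'E_{jj}$. Moreover,
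$$
|s_j|\le2\sqrt{z_j'}\,\Bigl|\sqrt{z_j'}-\sqrt{z_j}\Bigr|+\Bigl(\sqrt{z_j'}-\sqrt{z_j}\Bigr)^2 .
$$
The triangle inequality, Cauchy--Schwarz, and \eqref{eq:hell} now imply
\begin{equation}\label{eq:new}
\|s\|_E\le\sum_j\sqrt{E_{jj}}\,|s_j|\le2\sqrt{3\alpha\alpha'}+\alpha\le3\alpha+2\alpha' .
\end{equation}

\emph{Summation.} The potential is nonnegative when $C=0$, and we have shown that it never decreases. Inserting a fixed point of $K_N'$ shows that it never exceeds $\log n+1=D$. Thus the increments $\alpha+\alpha'$ sum to at most $D$. Since $\|s\|_{C+E}\le\|s\|_C+\|s\|_E$, the claim follows from \eqref{eq:old} and \eqref{eq:new}.
\end{proof}

\subsection{Learning the covariance}
For $S\succeq0$, $w\in\R^n_+$, and $W=\diag(w)$, put
$$
\Psi(S,w):=\tr\bigl(W^{1/2}SW^{1/2}\bigr)^{1/2}=\tr\bigl(S^{1/2}WS^{1/2}\bigr)^{1/2}.
$$
This function increases in both arguments and is homogeneous of degree $1/2$ in $w$. For vectors $h_1,\dots,h_N$, define
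\begin{equation}\label{eq:Gamma}
\Gamma:=\max_{w\in\Delta}\Psi\Bigl(\sum_kh_kh_k^\top,w\Bigr)
=\max\Bigl\{\sum_k\ip{h_k}{W^{1/2}u_k}:\ w\in\Delta,\ \sum_ku_ku_k^\top\preceq\Id\Bigr\}.
\end{equation}
The equality is the duality between the nuclear and operator norms.

For $w>0$, let
$$
\mathsf B(S,w):=W^{-1/2}\bigl(W^{1/2}SW^{1/2}\bigr)^{1/2}W^{-1/2}.
$$
By operator monotonicity of the square root, this is the largest $X\succeq0$ with $XWX\preceq S$. Hence it increases with $S$ and decreases with $w$.

Fix $\theta>0$, and start from $S=C=0$ and $w_j=1/n$. The routine $\textsc{Learn}(h)$ performs the following substep $3n^2$ times:
$$
\begin{gathered}
S_+=S+\frac{hh^\top}{3n^2},\qquad E=\mathsf B(S_+,w)-\mathsf B(S,w),\\
S\gets S_+,\qquad C\gets C+E,\qquad w_j\gets w_j(1+E_{jj}/\theta)\quad(1\le j\le n).
\end{gathered}
$$

\begin{lemma}[Online factorization]\label{lem:learn}
Let $C_k$ be the matrix $C$ after $\textsc{Learn}(h_1),\dots,\textsc{Learn}(h_k)$. If $\Gamma\le\theta$, then $C_k$ increases with $k$, its diagonal entries are at most $\theta\log_2(3n)$, and there are $\beta_k\ge0$ with
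$$
h_kh_k^\top\preceq2\beta_kC_k,\qquad \sum_{k=1}^N\beta_k\le2\theta .
$$
\end{lemma}
\begin{proof}
Monotonicity of $\mathsf B$ gives $E\succeq0$. It also shows by induction that $C\succeq\mathsf B(S,w)$, both before and after each weight update.

Let $\beta$ be the sum of $\tr(WE)$ over the substeps made so far, with $W$ taken before the weight update. Then $\|w\|_1=1+\beta/\theta$. Since $\tr(WE)=\Psi(S_+,w)-\Psi(S,w)$ and $w$ increases, we have $\beta\le\Psi(S,w)\le\theta\|w\|_1^{1/2}$. Therefore $\|w\|_1\le3$ and $\beta\le2\theta$ at all times.

In one substep, put $f=W^{1/2}h/\sqrt{3n^2}$, $Y=(W^{1/2}SW^{1/2})^{1/2}$, and $Y_+=(Y^2+ff^\top)^{1/2}$. Then $E=W^{-1/2}(Y_+-Y)W^{-1/2}$. Testing \eqref{eq:Gamma} at the vertices of $\Delta$ gives $\|h\|_\infty\le\theta$, so $\|f\|_2\le\theta/n$. From $Y_+\preceq Y+\|f\|_2\Id$ and $w_j\ge1/n$ we obtain $E_{jj}\le\theta$. Since $1+t\ge2^t$ on $[0,1]$, it follows that $3\ge w_j\ge2^{C_{jj}/\theta}/n$. This is the diagonal bound.

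The range of $Y_+$ contains $f$ and the range of $Y$. With inverses taken on this range,
$$
0\le\bigl\|Y_+^{1/2}-Y_+^{-1/2}Y\bigr\|_{\rm F}^2=2\tr(Y_+-Y)-f^\top Y_+^{-1}f .
$$
Hence $ff^\top\preceq2\tr(Y_+-Y)\,Y_+$. For a substep of the $k$th call, this gives
$$
\frac{h_kh_k^\top}{3n^2}\preceq2\tr(WE)\,\mathsf B(S_+,w)\preceq2\tr(WE)\,C_k .
$$
Sum over these substeps, and let $\beta_k$ be their contribution to $\beta$.
\end{proof}

From now on we take
\begin{equation}\label{eq:theta}
\theta:=\frac{N^{3/2}}{\Xi},\qquad \Xi:=c_1D^{3/2}\sqrt{\log N},\qquad \widehat C:=\frac{C}{\theta\log_2(3n)},
\end{equation}
where $c_1\ge1$ is the absolute constant of the next proposition.

\begin{proposition}[Witnesses have large nuclear norm]\label{prop:chase}
Let $K_k,K_k'$ be as in Lemma~\ref{lem:move}, let $C_k$ be as in Lemma~\ref{lem:learn}, and put $s_k=z(K_k',\widehat C_{k-1})-z(K_k,\widehat C_{k-1})$. If $\ip{h_k}{s_k}\ge1$ for $k=1,\dots,N$, then $\Gamma>\theta$.
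\end{proposition}
\begin{proof}
Suppose $\Gamma\le\theta$. Lemma~\ref{lem:learn} gives $1\le2\beta_k\|s_k\|_{C_k}^2$, and Lemma~\ref{lem:move} applies to the matrices $\widehat C_k$. Take cube roots, sum, and use H\"older's inequality:
$$
N\le\Bigl(2\sum_k\beta_k\Bigr)^{1/3}\Bigl(\sum_k\|s_k\|_{C_k}\Bigr)^{2/3}\le\bigl(c\,\theta^2D^3\log N\bigr)^{1/3}.
$$
This contradicts \eqref{eq:theta} when $c_1^2>c$.
\end{proof}

\section{A level method with radial averaging}\label{sec:method}

\subsection{A tangent search}
Let $G\in\mathcal C$ and $y,z\in\Delta$. Denote by $a_t$ the tangent affine function of $G$ at $y+t(z-y)$. Its error at $y$ is $e(t)=G(y)-a_t(y)$, and
$$
e(0)=0,\qquad e'(t)=t\,(z-y)^\top\nabla^2G(y+t(z-y))(z-y)\in[0,4L].
$$
The routine $\textsc{Tangent}(G,y,z,\tau)$ returns $(t,a_t)$. It takes $t=1$ if $e(1)\le2\tau$. Otherwise it finds $t$ with $\tau\le e(t)\le2\tau$ by bisection. It evaluates $G$ and $\nabla G$ at $O(\log(2+L/\tau))$ points.

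\begin{lemma}[Decrease or witness]\label{lem:round}
Let $y,z,z'\in\dom T$, $(t,a)=\textsc{Tangent}(G,y,z,2\tau)$, and $(t',a')=\textsc{Tangent}(G,y,z',\tau)$. Suppose $a(z')+T(z')\le\ell$.
\begin{enumerate}
\item If $a'(z')+T(z')\le(G+T)(y)-\tau$, then $(G+T)(y+t'(z'-y))\le(G+T)(y)-\tau$.
\item Otherwise, $\ip{\nabla a'-\nabla a}{z'-z}>(G+T)(y)-\tau-\ell$.
\item If $\|v\|_1\le1$ and $0<\rho\le1$, then
$\rho\ip{\nabla a'-\nabla a}{v}\le6\tau+\rho^2\bigl(v^\top\nabla^2G(y)v+M\rho^\nu\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e\le4\tau$ and $e'\le2\tau$ be the errors of $a$ and $a'$ at $y$.

For part 1, $G=a'$ at the new point. Convexity of $a'+T$ bounds the new value by $(G+T)(y)-(1-t')e'-t'\tau$. Either $t'=1$ or $e'\ge\tau$, which proves the claim.

For part 2, the affine function $a'-a$ is nonpositive at $y+t(z-y)$, where $a=G$. If $t<1$, then $e\ge2\tau\ge e'$, so $a'-a$ is nonnegative at $y$. In either case $(a'-a)(z)\le0$. By hypothesis, $(a'-a)(z')>(G+T)(y)-\tau-\ell$. Subtract the two inequalities.

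For part 3, add $a'(y+\rho v)\le G(y+\rho v)$ and $a(y-\rho v)\le G(y-\rho v)$. This bounds the left side by $e+e'+G(y+\rho v)+G(y-\rho v)-2G(y)$. Now apply \eqref{eq:smooth}.
\end{proof}

\subsection{Radial averaging}
Fix an integer $I\ge2$. For $i=1,\dots,I$, let $t_i=1-2^{-i}$, and let $\omega_i$ be proportional to $16^{-i}$ with $\sum_i\omega_i=1$. Then $15\cdot16^{-i}\le\omega_i\le16^{1-i}$. Given $G\in\mathcal C$ and an \emph{anchor} $y\in\dom T$, define $p_i(x)=y+t_i(x-y)$ and
$$
G^y(x):=G(y)+\sum_{i=1}^I\omega_i\,\frac{G(p_i(x))-G(y)}{t_i}.
$$
Convexity gives $G^y\le G$ on $\B$. Since
\begin{equation}\label{eq:hessavg}
\nabla^2G^y(x)=\sum_i\omega_it_i\nabla^2G(p_i(x)),
\end{equation}
we also have $G^y\in\mathcal C$. For $x\in\dom T$, put
$$
Q_i(x):=\frac{G(p_i(x))-G(y)}{t_i}+T(x)-T(y).
$$
Difference quotients of a convex function increase, so $Q_1\le\dots\le Q_I$. Moreover,
\begin{equation}\label{eq:Q}
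(G^y+T)(x)=(G+T)(y)+\sum_i\omega_iQ_i(x),\qquad
(G+T)\Bigl(\frac{x+y}2\Bigr)\le(G+T)(y)+\frac{Q_1(x)}2 .
\end{equation}
Thus a decrease of $G^y+T$ yields a decrease of $G+T$.

\subsection{The algorithm}
Choose an integer depth $1\le J\le\Lambda$, and put
\begin{equation}\label{eq:q}
q:=2+\frac{3\nu}2-\frac{\nu}{2J}.
\end{equation}
A \emph{phase} starts from a point $y_0\in\dom T$ and a target decrease $\delta\in(\eps/12,L/6]$. With a large absolute constant $c_2$, its parameters are
\begin{equation}\label{eq:param}
\begin{gathered}
Z=c_28^JD^3\Lambda,\qquad N=\Bigl\lceil Z\bigl((L/\delta)^{1/3}+(M/\delta)^{1/q}\bigr)\Bigr\rceil,\\
b=\lceil N^{1/J}\rceil,\qquad I=1+\lceil\log_{16}N\rceil,\qquad \tau_j=\delta b^{-j},\qquad \ell=P(y_0)-6\delta .
\end{gathered}
\end{equation}
The phase resets $(S,w,C)$ and sets $K=\{x:a_0(x)+T(x)\le\ell\}$, where $a_0$ is the tangent of $F$ at $y_0$. It then calls $\textsc{Descend}(0,F,y_0)$. All recursive calls share $K$ and $(S,w,C)$. The phase stops immediately if $K$ is ever empty.

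\begin{algorithm}[H]
\caption{$\textsc{Descend}(j,G,y)$}\label{alg}
\begin{algorithmic}[1]
\IF{$j<J$}
\STATE Set $x=y$, and form $G^y$ and $Q_1$ from $G$ and $y$.
\STATE \textbf{while} $Q_1(x)>-2\tau_j$ \textbf{do} $x\gets\textsc{Descend}(j+1,G^y,x)$.
\STATE \textbf{return} $(x+y)/2$.
\ENDIF
\LOOP
\STATE Set $z=z(K,\widehat C)$ and $(t,a)=\textsc{Tangent}(G,y,z,2\tau_J)$.
\STATE Cut: $K\gets K\cap\{x:a(x)+T(x)\le\ell\}$.
\STATE Set $z'=z(K,\widehat C)$ and $(t',a')=\textsc{Tangent}(G,y,z',\tau_J)$.
\STATE \textbf{if} $a'(z')+T(z')\le(G+T)(y)-\tau_J$ \textbf{then return} $y+t'(z'-y)$.
\STATE Form the witness $h=(\nabla a'-\nabla a)/\delta$ and call $\textsc{Learn}(h)$.
\ENDLOOP
\end{algorithmic}
\end{algorithm}

The set $K$ is compact, convex, and contained in $\dom T$. Hence every evaluation takes place in $\dom T$. The larger ball in (A) enters only the analysis.

\begin{lemma}[Invariants of a phase]\label{lem:inv}
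A completed call at depth $j$ decreases $G+T$ by at least $\tau_j$. There are at most $(2b)^j$ calls at depth $j$. The anchor $x$ of every child of a call at depth $j<J$ satisfies
\begin{equation}\label{eq:child}
Q_1(x)>-2\tau_j,\qquad \sum_i\omega_iQ_i(x)\le0 .
\end{equation}
Every witness satisfies $\ip h{z'-z}\ge1$. If $K$ becomes empty, then $\min P>P(y_0)-6\delta$.
\end{lemma}
\begin{proof}
The decrease follows from Lemma~\ref{lem:round} at depth $J$ and from \eqref{eq:Q} at smaller depths. Each completed child lowers $\sum_i\omega_iQ_i(x)$ by at least $\tau_j/b$, starting from zero. This sum is at least $Q_1(x)$. Hence a call has at most $2b$ children, and \eqref{eq:child} holds.

By \eqref{eq:Q} and \eqref{eq:child}, the objective value at a child's anchor is at most $2\tau_j$ below the value at its parent's anchor. Since $b\ge2$, every call at depth $J$ has $(G+T)(y)\ge P(y_0)-4\delta$. Thus $(G+T)(y)-\tau_J-\ell\ge\delta$, and part 2 of Lemma~\ref{lem:round} gives $\ip h{z'-z}\ge1$.

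Finally, every function $G$ in the recursion is a convex minorant of $F$ on $\B$. So $K$ always contains $\{P\le\ell\}$.
\end{proof}

The complete method first minimizes $a+T$, where $a$ is any tangent of $F$ at a point of $\dom T$. Since $a\le F\le a+2L$ on $\Delta$, the minimizer $y_0$ has objective gap at most $2L$. Set $\delta=L/6$, and run phases while $12\delta>\eps$. If a phase returns a point, that point replaces $y_0$. If $K$ becomes empty, halve $\delta$. By Lemma~\ref{lem:inv}, the gap of $y_0$ stays at most $12\delta$, and at most $13$ phases use each value of $\delta$.

\section{Convergence analysis}\label{sec:analysis}

\subsection{Proof outline}
It remains to show that a phase produces fewer than $N$ witnesses. Otherwise Proposition~\ref{prop:chase} gives $\Gamma>\theta$. By \eqref{eq:Gamma} and Lemma~\ref{lem:round}, $\Gamma$ is controlled by a sum $\sum_kv_k^\top H_kv_k$. Here $H_k$ is the Hessian at the anchor of the $k$th witness, and $\sum_kv_kv_k^\top\preceq W$ for some $w\in\Delta$.

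If all $H_k$ were equal, this sum would be at most $L$, whatever the value of $N$. That is the source of the cube root. The Hessians do vary, but convexity bounds the Hessian at a child's anchor by a constant times the Hessian at its parent's anchor, plus an error. Applying this comparison to all witnesses of one call together keeps the total error small.

\subsection{Comparison of Hessians}
The following estimate is in the spirit of the engulfing property of sections of a convex function \cite{GH}.

\begin{lemma}[Hessian comparison]\label{lem:compare}
Let $G\in\mathcal C$, $x,y\in\dom T$, and $\tau>0$. Suppose that $Q_1(x)>-2\tau$ and $\sum_i\omega_iQ_i(x)\le0$. Let $v_k=W^{1/2}u_k$ for $k=1,\dots,r$, where $w\in\Delta$ and $\sum_ku_ku_k^\top\preceq\Id$. Write $\mathcal LG(p)=\sum_kv_k^\top\nabla^2G(p)v_k$. Then
$$
\mathcal LG^y(x)\le5\,\mathcal LG(y)+192\bigl(M^2\tau^\nu r^{1+\nu}\bigr)^{1/(2+\nu)}+16^{1-I}rL .
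$$
\end{lemma}
\begin{proof}
\emph{Spherical means.} Let $V$ have columns $v_k$, and put $\Pi=\sum_ku_ku_k^\top$. Cauchy--Schwarz gives $\|V\zeta\|_1\le\|\zeta\|_2$ for $\zeta\in\R^r$. It also gives
$$
\sum_{i,j}|(VV^\top)_{ij}|=\sum_{i,j}\sqrt{w_iw_j}\,|\Pi_{ij}|\le\|\Pi\|_{\rm F}\le\sqrt r .
$$
Hence
\begin{equation}\label{eq:holder}
|\mathcal LG(p)-\mathcal LG(p')|\le\sqrt r\,M\|p-p'\|_1^\nu .
\end{equation}
For $p\in\Delta$ and $0<\rho\le1$, let $\mathfrak m_p(\rho)$ be the mean of $G(p+V\zeta)-G(p)$ over the sphere $\|\zeta\|_2=\rho$. The Laplacian of $\zeta\mapsto G(p+V\zeta)$ is $\mathcal LG(p+V\zeta)$. By the divergence theorem, $\mathfrak m_p'(\rho)$ is $\rho/r$ times the mean of this Laplacian over the ball of radius $\rho$. Thus \eqref{eq:holder} gives
\begin{equation}\label{eq:sphere}
\Bigl|\frac{2r}{\rho^2}\,\mathfrak m_p(\rho)-\mathcal LG(p)\Bigr|\le\sqrt r\,M\rho^\nu .
\end{equation}

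\emph{One segment.} Let $p=\mu y+(1-\mu)p'$ with $p'\in\Delta$ and $0<\mu\le1$. Let $\gamma=\mu G(y)+(1-\mu)G(p')-G(p)$ be the gap in Jensen's inequality. Convexity gives
$$
G(p+\mu V\zeta)\le\mu G(y+V\zeta)+(1-\mu)G(p').
$$
Averaging over the sphere yields $\mathfrak m_p(\mu\rho)\le\mu\,\mathfrak m_y(\rho)+\gamma$. By \eqref{eq:sphere},
\begin{equation}\label{eq:engulf}
\mathcal LG(p)\le\frac{\mathcal LG(y)}{\mu}+\frac{2\sqrt r\,M\rho^\nu}{\mu}+\frac{2r\gamma}{\mu^2\rho^2}.
\end{equation}
For $\rho>1$, this inequality follows directly from \eqref{eq:holder}, because $\|p-y\|_1\le2$. It therefore holds for every $\rho>0$.

\emph{Summation along the ray.} For $i<I$, take $p=p_i(x)$ and $p'=p_{i+1}(x)$. Then $\mu=1-t_i/t_{i+1}\ge2^{-i-1}$ and $\gamma=t_i(Q_{i+1}(x)-Q_i(x))$. The numbers $Q_i(x)+2\tau$ are positive, and their $\omega$-average is at most $2\tau$. Hence
$$
\gamma\le Q_{i+1}(x)+2\tau\le2\tau/\omega_{i+1}\le3\tau\,16^i .
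$$
Use \eqref{eq:engulf} with radius $4^i\rho$, and multiply by $\omega_it_i\le16^{1-i}$:
$$
\omega_it_i\,\mathcal LG(p_i(x))\le32\cdot8^{-i}\mathcal LG(y)+64\cdot2^{-i}\sqrt r\,M\rho^\nu+384\cdot4^{-i}\frac{r\tau}{\rho^2}.
$$
The term $i=I$ is at most $16^{1-I}rL$, since $\|v_k\|_1\le1$. Summing in \eqref{eq:hessavg} gives
$$
\mathcal LG^y(x)\le5\,\mathcal LG(y)+64\sqrt r\,M\rho^\nu+128\,r\tau\rho^{-2}+16^{1-I}rL .
$$
Choose $\rho^{2+\nu}=\sqrt r\,\tau/M$, or let $\rho\to\infty$ if $M=0$.
\end{proof}

\subsection{The global rate}\label{sec:global}

\begin{proposition}[Number of witnesses]\label{prop:count}
If $c_2$ is a sufficiently large absolute constant, each phase produces fewer than $N$ witnesses.
\end{proposition}
\begin{proof}
We first record what the parameters provide. By \eqref{eq:param} and $q\ge2$,
\begin{equation}\label{eq:LM}
N\ge Z,\qquad L\le\delta N^3Z^{-3},\qquad M\le\delta N^qZ^{-2}.
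\end{equation}
Since $J\le\Lambda$ and $\delta>\eps/12$, we have $\log N\le c(\Lambda+\log D+\log c_2)$. Hence $\Xi^2\le c(\log c_2)D^4\Lambda$, whereas $Z^{4/3}\ge c_2^{4/3}16^JD^4\Lambda$. For any prescribed constant $c_3\ge1$, a large $c_2$ therefore ensures
\begin{equation}\label{eq:Z}
Z^{4/3}\ge c_3\,10^J\,\Xi^2 .
\end{equation}
In particular, we may assume $\theta\ge12$.

Suppose the phase produces $N$ witnesses $h_1,\dots,h_N$. The set $K$ only shrinks, and $C$ changes only when a witness occurs. By Lemma~\ref{lem:inv} and Proposition~\ref{prop:chase}, $\Gamma>\theta$. We will show that $\Gamma\le\theta$.

Choose $w$ and $u_k$ attaining \eqref{eq:Gamma}, and put $v_k=W^{1/2}u_k$. For each $j\le J$, witness $k$ belongs to exactly one call at depth $j$. Let $G_{j,k}$ and $y_{j,k}$ be the function and anchor of that call, and define
$$
\mathcal H_j:=\sum_{k=1}^Nv_k^\top\nabla^2G_{j,k}(y_{j,k})\,v_k .
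$$
There is one call at depth zero. Since $\sum_kv_kv_k^\top\preceq W$, we have $\mathcal H_0\le\tr(W\nabla^2F(y_0))\le L$.

Apply Lemma~\ref{lem:compare} to each call at depth $j+1$, using the vectors $v_k$ of its witnesses. Its hypotheses hold by \eqref{eq:child}. There are at most $(2b)^{j+1}$ such calls, and their numbers $r$ of witnesses sum to $N$. H\"older's inequality and $16^{1-I}\le1/N$ give
$$
\mathcal H_{j+1}\le5\mathcal H_j+192\bigl(M^2\tau_j^\nu(2b)^{j+1}N^{1+\nu}\bigr)^{1/(2+\nu)}+L .
$$
For $j<J$, the bound $b\le2N^{1/J}$ implies
$$
\tau_j^\nu(2b)^{j+1}\le\delta^\nu2^Jb^{\nu+J(1-\nu)}\le4^J\delta^\nu N^{1-\nu+\nu/J}.
$$
Iterate the recursion, and use \eqref{eq:LM} with the identity $2q+2+\nu/J=3(2+\nu)$:
\begin{equation}\label{eq:HJ}
\mathcal H_J\le c\,10^J\Bigl(L+\bigl(M^2\delta^\nu N^{2+\nu/J}\bigr)^{1/(2+\nu)}\Bigr)
\le c\,10^J\delta N^3Z^{-4/3}\le\frac{\delta\theta^2}{48}.
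\end{equation}
The last step uses \eqref{eq:Z} with $c_3$ large and $\theta^2=N^3/\Xi^2$.

Now put $\rho=12/\theta\le1$. Since $q\le2+3\nu/2$ and $\Xi\ge1$, \eqref{eq:LM} and \eqref{eq:Z} also give
\begin{equation}\label{eq:rem}
NM\rho^\nu\le12\,\delta N^3\,\Xi\,Z^{-2}=12\,\delta\theta^2\,\Xi^3Z^{-2}\le\frac{\delta\theta^2}{48}.
\end{equation}
Sum part 3 of Lemma~\ref{lem:round} over the witnesses, with $v=v_k$. Using $N\tau_J\le\delta$, \eqref{eq:HJ}, and \eqref{eq:rem}, we obtain
$$
\Gamma=\sum_k\ip{h_k}{v_k}\le\frac{6N\tau_J}{\delta\rho}+\frac\rho\delta\bigl(\mathcal H_J+NM\rho^\nu\bigr)\le\frac\theta2+\frac\theta2 .
$$
This is the desired contradiction.
\end{proof}

\begin{theorem}[Global gradient complexity]\label{thm:upper}
Assume {\rm(A)} and $\kappa_L\ge1$. For every integer $1\le J\le\Lambda$, the deterministic method of Section~\ref{sec:method} finds an $\eps$-solution with at most
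\begin{equation}\label{eq:upper}
D^4(c\Lambda)^{J+2}\Bigl(\kappa_L^{1/3}+\kappa_M^{1/q}\Bigr),\qquad q=2+\frac{3\nu}2-\frac{\nu}{2J},
\end{equation}
evaluations, all in $\dom T$. In particular, if the Hessian is Lipschitz, then $J=1$ gives
$$
O\Bigl(D^4\Lambda^3\Bigl(\frac{LR^2+MR^3}{\eps}\Bigr)^{1/3}\Bigr)\quad\text{evaluations.}
$$
\end{theorem}
\begin{proof}
Each pass through the loop at depth $J$ produces a witness or ends a call. By Proposition~\ref{prop:count} and Lemma~\ref{lem:inv}, a phase has at most $N+(2b)^J\le2\cdot4^JN$ passes. Each pass evaluates a function of depth $J$ at $O(\log(2+L/\tau_J))=O(\Lambda+\log D)$ points. The anchors and the tests at smaller depths add $O((2b)^J)$ evaluations of functions of depth at most $J$.

With anchor values stored, each of these evaluations costs at most $I^J$ evaluations of $F$, where $I=O(\Lambda+\log D)$. Since $J+1\le2\Lambda$,
$$
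(\Lambda+\log D)^{J+1}\le(2\Lambda)^{J+1}\Bigl(1+\frac{\log D}{2\Lambda}\Bigr)^{J+1}\le(2\Lambda)^{J+1}D .
$$
A phase therefore costs at most $D^4(c\Lambda)^{J+2}\bigl((L/\delta)^{1/3}+(M/\delta)^{1/q}\bigr)$ evaluations. The values of $\delta$ decrease geometrically and exceed $\eps/12$, and each is used at most $13$ times. Summing proves \eqref{eq:upper}. The final point has gap at most $12\delta\le\eps$.
\end{proof}

If $\nu>2/3$, a fixed depth already gives $q\ge3$. For fixed $L,M,R$, the rate is then $N^{-3}$ up to logarithms.

\begin{remark}
Exact centers are not needed. A point of $K$ within $\ell_1$ distance $1/N$ of the center suffices, since such errors add at most $2$ to the sum in Lemma~\ref{lem:move}. The mean of $k$ independent samples $x_{K,\widehat C}(g)$ lies in $K$ and has expected $\ell_1$ error at most $\sqrt{n/k}$. A randomized version therefore solves polynomially many entropy minimization problems per center. We do not claim that this is fast in practice.
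\end{remark}

\subsection{Strongly convex regularizers}
We return to the original variables $x\in\R^m$.

\begin{corollary}[Cube-root linear convergence]\label{cor:strong}
Let $T$ be proper, closed, and $\sigma$-strongly convex in $\ell_1$, with $\dom T\subseteq B(0,1)$. Let $F$ be convex and $C^2$ near $B(0,5)$ and satisfy \eqref{eq:smooth} on this ball, with $L\ge\sigma$. Put $\Lambda_\sigma=\log(3+(L+M)/\sigma)$. Then an $\eps$-solution can be found with
$$
O\Bigl(D^4\Lambda_\sigma^3\Bigl[\Bigl(\frac L\sigma\Bigr)^{1/3}\log\Bigl(2+\frac\sigma\eps\Bigr)+\frac1\nu\Bigl(\frac M\sigma\Bigr)^{1/(2+\nu)}\Bigr]\Bigr)
$$
evaluations.
\end{corollary}
\begin{proof}
Use Theorem~\ref{thm:upper} with $J=1$, so that $q=2+\nu$. One run gives a point $x_0$ with gap at most $\sigma$. Suppose $x_i$ has gap at most $2^{-i}\sigma$. Strong convexity places the minimizer in $B(x_i,R_i)$, where $R_i^2=2^{1-i}$. Add the indicator of this ball to $T$, and solve to accuracy $2^{-i-1}\sigma$. This run has $\kappa_L=4L/\sigma$ and $\kappa_M=4MR_i^\nu/\sigma$. Sum the costs, using $\sum_iR_i^{\nu/(2+\nu)}\le c/\nu$.
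\end{proof}

\section{Lower bounds}\label{sec:lower}
In this section $T$ is the indicator of $B(0,R)$, and methods may evaluate $F$ anywhere in $\R^m$. Both constructions adapt known ones. The first uses the Wishart argument of \cite{BHSW}. The second is a smoothed maximum, as in \cite{GN,CGM,GKNS}, with the two constants $L$ and $M$ controlled together.

\subsection{Quadratics}
\begin{proposition}[The cube root is necessary]\label{prop:quad}
There is an absolute constant $c>0$ with the following property. Let $d$ be an integer with $4\le d\le\min\{m,c\kappa_L^{1/3}\}$. Suppose a randomized method finds an $\eps$-solution with probability at least $2/3$ for every convex quadratic with $\|\nabla^2F\|_{\max}\le L$. Then it needs more than $d/2-1$ evaluations.
\end{proposition}
\begin{proof}
Let $X$ be an $r\times(d+1)$ standard Gaussian matrix, let $A=X^\top X$, and put $F(x)=\frac12(1,x)^\top A(1,x)$ for $x\in\R^d$. Any further variables are ignored. We compare the cases $r=d$ and $r=d+1$.

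If $r=d$, the kernel of $X$ is a uniformly random line. With probability at least $0.99$, $F$ vanishes at a point of $\ell_1$ norm at most $c_4d$, and $\|A\|_{\max}\le c_4d$. Here $c_4$ is absolute. If $r=d+1$, then $2\inf F$ is the squared distance from one column of $X$ to the span of the others. It has law $\chi^2_1$, so $\inf F>\eps_0$ with probability at least $0.99$, for an absolute $\eps_0>0$.

By scaling, we may assume $R=c_4d$, $\eps=\eps_0$, and $L\ge c_4d$. Suppose the method makes at most $d/2-1$ evaluations, and add one at its output. The last value is at most $\eps_0$ with probability at least $0.66$ when $r=d$, and at most $0.01$ when $r=d+1$. Thus at most $d/2$ products with $A$ distinguish the two cases with advantage $0.65$.

Fix the random seed and orthonormalize the queries. In a basis beginning with the first query,
$$
A=\begin{pmatrix}a&\sqrt a\,\beta^\top\\ \sqrt a\,\beta&\beta\beta^\top+A'\end{pmatrix}.
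$$
Here $a\sim\chi^2_r$, $\beta$ is standard Gaussian, and $A'$ is Wishart with $r-1$ degrees of freedom. These three objects are independent. The first product reveals $(a,\beta)$, and later products amount to queries to $A'$. By induction, the transcript is a fixed function of independent variables $a_i\sim\chi^2_{r-i+1}$, $i\le d/2$, and of Gaussian vectors whose laws do not depend on $r$.

The Hellinger affinity of $\chi^2_k$ and $\chi^2_{k+1}$ is
$$
\frac{\mathrm{Gamma}(k/2+1/4)}{\sqrt{\mathrm{Gamma}(k/2)\,\mathrm{Gamma}(k/2+1/2)}}\ge e^{-1/(8k)}\qquad(k\ge2),
$$
because $(\log\mathrm{Gamma})''(t)\le2/t$ for $t\ge1$. All relevant $k$ are at least $d/2$, so the product of the affinities is at least $e^{-1/8}$. The total variation distance between the transcripts is then at most $(1-e^{-1/4})^{1/2}<1/2$, a contradiction.
\end{proof}

The exponent $1/3$ in Corollary~\ref{cor:strong} is therefore optimal as well. Move this instance to the simplex and add $\sigma\Ent$ with $\sigma\log n=\eps/2$. An $\eps/2$-solution of the regularized problem is an $\eps$-solution of the original one.

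\subsection{H\"older continuous Hessians}
\begin{proposition}[Lower bound for local oracles]\label{prop:local}
There is an absolute constant $c>0$ with the following property. Let $k$ be a positive integer with $k\le m/4$ and
$$
k\le\frac{c}{\log(3+\kappa_L)}\min\bigl\{\kappa_L^{1/2},\kappa_M^{2/(4+3\nu)}\bigr\}.
$$
Every deterministic method that finds an $\eps$-solution under {\rm(A)} needs at least $k$ evaluations. This holds even if an evaluation reveals the germ of $F$ at the query point.
\end{proposition}
\begin{proof}
Take $R=1$. Put $p=3+\log k$, $\chi(u)=\frac p{p+1}(1+u/p)_+^{p+1}$, and
$$
\phi(t):=\min_{s\in\R}\Bigl\{s+\sum_{i=1}^k\chi(t_i-s)\Bigr\},\qquad t\in\R^k .
$$
The function $\phi$ is convex. Its minimizer $s(t)$ is determined by $\sum_i\pi_i=1$, where $\pi_i=\chi'(t_i-s)$. Hence $\max t\le s(t)<\max t+p$, and $s$ is $1$-Lipschitz in $\ell_\infty$. It follows that
$$
\max t\le\phi(t)\le\max t+p+1 .
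$$
A coordinate with $t_i<\max t-p$ can be deleted without changing $\phi$ near $t$.

Implicit differentiation gives
$$
u^\top\nabla^2\phi(t)u=\min_{a\in\R}\sum_i\chi''(t_i-s)(u_i-a)^2,
$$
and the minimizer satisfies $|a|\le\|u\|_\infty$. By concavity,
$$
\sum_i\chi''(t_i-s)=\sum_i\pi_i^{1-1/p}\le e,\qquad
\sum_i\chi'''(t_i-s)\le\sum_i\pi_i^{1-2/p}\le e^2 .
$$
Thus $\nabla^2\phi$, as a bilinear form on $\ell_\infty^k$, is bounded and Lipschitz with absolute constants. It is therefore $\nu$-H\"older with an absolute constant.

Let $x_1,\dots,x_{k-1}$ be the queries and $x_k$ the output. After seeing $x_j$, choose $u_j$ to be a vertex of the set of vectors in $[-1,1]^m$ orthogonal to $x_1,\dots,x_j,u_1,\dots,u_{j-1}$. At least $m-2k$ of its coordinates are $\pm1$, so $\|u_j\|_2^2\ge m/2$. Define
$$
F(x):=\frac{\eps}{pk}\,\phi\Bigl(\bigl(\ip{u_i}{x}/\eta-2pi\bigr)_{i=1}^k\Bigr),\qquad \eta:=\frac1{4pk\sqrt{2k}} .
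$$
At $x_j$, the $i$th argument equals $-2pi$ for every $i\ge j$. The arguments with $i>j$ can be deleted. So the $j$th answer depends only on $u_1,\dots,u_j$, and the construction is consistent.

We have $F(x_k)\ge-2\eps$. The point $x^\circ=-(2k)^{-1/2}\sum_iu_i/\|u_i\|_2^2$ satisfies $\|x^\circ\|_1\le\sqrt m\,\|x^\circ\|_2\le1$ and $F(x^\circ)\le-4\eps$. Hence $x_k$ is not an $\eps$-solution. Finally, $\|u_i\|_\infty\le1$, so $F$ satisfies \eqref{eq:smooth} with constants of order
$$
\frac{\eps}{pk\eta^2}\asymp\eps pk^2,\qquad \frac{\eps}{pk\eta^{2+\nu}}\asymp\eps p^{1+\nu}k^{2+3\nu/2}.
$$
The restriction on $k$ makes them at most $L$ and $M$.
\end{proof}

\subsection{The minimax complexity}
\begin{corollary}[Optimal number of gradients]\label{cor:minimax}
Let $\mathcal N$ be given by \eqref{eq:formula} and put $\lambda=\log(16+\kappa_L)$. Suppose $m\ge\mathcal N$. The least number $N^\star$ of evaluations with which a deterministic method solves every instance of {\rm(A)} satisfies
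$$
\frac{\mathcal N}{c\lambda}-1\le N^\star\le D^4\,\mathcal N\exp\bigl(c\sqrt{\lambda\log\lambda}\bigr).
$$
The upper bound holds in every dimension.
\end{corollary}
\begin{proof}
The lower bound follows from Propositions~\ref{prop:quad} and~\ref{prop:local}, since
$\mathcal N\le\kappa_L^{1/3}+\min\{\kappa_L^{1/2},\kappa_M^{2/(4+3\nu)}\}$.

If $\mathcal N=\kappa_L^{1/2}$, use the accelerated method with entropy on the simplex, which needs $O(\sqrt{D\kappa_L})$ evaluations \cite{Nesterov,DG}. Otherwise $\kappa_M\le\kappa_L^2$, so $\Lambda\le c\lambda$. Since $1/q\le2/(4+3\nu)+1/(8J)$, the bound \eqref{eq:upper} is at most $D^4(c\Lambda)^{J+2}e^{\Lambda/(8J)}\mathcal N$. Choose $J\le\Lambda$ of order $\sqrt{\lambda/\log\lambda}$.
\end{proof}

\section{Entropic JKO steps}\label{sec:jko}
Let $\rho^0$ be a probability vector on $m$ cells, and let $(c_{ij})$ be any cost matrix. In this section $\tau$ is the step parameter and $\gamma$ is the entropic weight. One JKO step minimizes $F+T$ with
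$$
T(\rho)=U(\rho)+\frac1\tau\min\Bigl\{\sum_{i,j}\pi_{ij}(c_{ij}+\gamma\log\pi_{ij}):\ \pi\ge0,\ \pi\mathbf 1=\rho^0,\ \pi^\top\mathbf 1=\rho\Bigr\}.
$$
The closed convex function $U$ collects the potential, the internal energy, and any density constraints. We assume that it is finite at some probability vector. It need not be smooth.

By Pinsker's inequality, the entropy of the plan is $1$-strongly convex in $\ell_1$. Taking a marginal does not increase $\ell_1$ distances. Hence $T$ is strongly convex in $\ell_1$ with modulus $\sigma=\gamma/\tau$.

For the interaction energy, take for example
$$
F(\rho)=\tfrac12\rho^\top A_0\rho+\sum_iw_i\,f\bigl((A_1\rho)_i\bigr).
$$
Here $A_0\succeq0$, $\|A_1\|_{\max}\le1$, $w$ is a probability vector, and $f$ is convex with $f''$ bounded and Lipschitz. Then \eqref{eq:smooth} holds with $\nu=1$, $L=\|A_0\|_{\max}+\sup f''$, and $M=\operatorname{Lip}(f'')$. For bounded kernels these constants do not depend on the mesh, whereas the Euclidean smoothness constant can be of order $m$. When $\tau L\ge\gamma$, Corollary~\ref{cor:strong} solves the step with
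$$
\widetilde O\Bigl(\Bigl(\frac{\tau L}{\gamma}\Bigr)^{1/3}\log\Bigl(2+\frac{\gamma}{\tau\eps}\Bigr)+\Bigl(\frac{\tau M}{\gamma}\Bigr)^{1/3}\Bigr)
$$
evaluations of the interaction energy. The bound holds for every $\rho^0$ and every cost, and $m$ enters only through logarithms.

This count is the relevant one when the interaction is the expensive part. In the experiments of \cite{CX} the transport oracle is the expensive part, and our theorem does not predict a shorter running time there.

\section{Conclusion and future work}\label{sec:conclusion}
On the simplex, square-root acceleration ceases to be optimal as soon as the Hessian is H\"older continuous. The gradient complexity is then the cost of minimizing a quadratic plus the cost of a second-order method, unless the classical accelerated bound is smaller. With a Lipschitz Hessian and fixed constants, the first term dominates and the optimal rate is $N^{-3}$.

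Three questions remain. The subpolynomial factor in Corollary~\ref{cor:minimax} may be reducible to a power of a logarithm. Our proof uses convexity of $F$ on a ball larger than the feasible set, and we do not know whether this is necessary. Finally, it would be useful to combine cube-root gradient complexity with square-root complexity for $\nabla T^*$ in one practical conditional gradient method.

\end{document}
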